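\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathcal T}
\newcommand{\I}{\mathcal I}
\newcommand{\OO}{\mathcal O}
\newcommand{\core}{\operatorname{core}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\HFr}{HF_{\mathrm{red}}}

\begin{document}
\title{Khovanov homology and the detection of $T(3,4)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Khovanov homology detects the torus knot $T(3,4)$. This knot is not alternating, and knot Floer homology fails to detect it. The proof compares two constraints on the Floer module of a branched double cover. One comes from $\mathrm{Pin}(2)$ symmetry, and the other from a taut foliation which we construct using normal surfaces.
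\end{abstract}

\section{Introduction}

Khovanov homology \cite{Kh} is defined as combinatorially as the Jones polynomial which it refines, and it is hard to see from the definition what it knows about a link. Its spectral sequences to Floer homology have supplied some answers. Kronheimer and Mrowka showed that it detects the unknot \cite{KM}. Hedden and Ni showed that its module structure detects unlinks \cite{HN}, by passing to the Floer module of the branched double cover. Batson and Seed then recovered this from the bigraded groups \cite{BaSe}.

Khovanov homology is also known to detect the trefoils \cite{BS1}, the figure-eight knot \cite{BDLLS}, the cinquefoils \cite{BHS} and $5_2$ \cite{BS2}. All of these knots are alternating and have genus at most two. All are detected by knot Floer homology as well (see \cite{FRW} for the cinquefoils). One may ask whether Khovanov homology can recognize a knot which knot Floer homology cannot. A natural test case is $T(3,4)$, which shares its knot Floer complex with the $(2,3)$--cable of the right-handed trefoil. Let $\F=\Z/2\Z$.

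\begin{theorem}\label{main}
Let $K\subset S^3$ be a link. If $Kh(K;\F)\cong Kh(T(3,4);\F)$ as bigraded vector spaces, then $K$ is $T(3,4)$.
\end{theorem}

Nahm's spectral sequence \cite{Nahm} will show that $K$ is an L-space knot of genus three. The difficulty is to prove that $K$ is not hyperbolic. The Ozsv\'ath--Szab\'o spectral sequence \cite{OS} tells us that the $\F[U]$--module $\HFr(\Sigma(K))$ of the branched double cover is cyclic, but not that it vanishes. As in \cite{HN}, we therefore study the module structure. Our first constraint is the following, where positive knots have negative signature.

\begin{proposition}\label{pin}
Let $K$ be a strongly quasipositive knot of genus $g$ with $\sigma(K)\equiv-2g\pmod 8$. Then $\HFr(\Sigma(K))\not\cong\F$.
\end{proposition}

On the other hand, F.~Lin proved that if a rational homology sphere has a co-oriented taut foliation, then $\HFr$ has a direct summand $\F$ \cite{Lin}. So we need a foliation.

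\begin{theorem}\label{cover}
If $K$ is a hyperbolic L-space knot, then $\Sigma(K)$ has a co-oriented taut foliation.
\end{theorem}

In particular $\Sigma(K)$ is not an L-space, as Moore had asked \cite[Question 1.3]{BBG}. The closest earlier result is due to Boyer, Gordon and Hu \cite{BGH}. They proved that $\pi_1(\Sigma(K))$ is left-orderable, by lifting to the line its action on the ideal circle of a pseudo-Anosov flow. We start from their action, determine its point stabilizers, and apply the next statement.

\begin{theorem}\label{action}
Let $Y$ be a hyperbolic rational homology sphere. Suppose that $\pi_1(Y)$ acts on $\R$ by homeomorphisms which commute with $t\mapsto t+1$, and that every point stabilizer is trivial or infinite cyclic. Then $Y$ has a co-oriented taut foliation.
\end{theorem}

Branched surfaces built from orders appear in \cite{Dun,Li}. Our exchange arguments are adapted from the theory of least area and least weight surfaces \cite{FHS,JR}. Foliations here are $C^0$. This suffices for Lin's theorem, since the contact approximations it uses exist by \cite{Cal,Bow,KR}.

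Theorem~\ref{main} concerns a single knot. Our argument falls short of detecting $T(3,5)$, for which $\HFr$ could have three generators. Nor does it classify the knots whose reduced Khovanov homology has dimension five.

\medskip
\noindent{\bf Outline:} Section 2 introduces equivariant families of normal surfaces and produces a minimal one. Section 3 draws a homological consequence from minimality, which Section 4 uses to prove Theorem~\ref{action}. Theorem~\ref{cover} is proved in Section 5. Section 6, which can be read first, contains the proofs of Proposition~\ref{pin} and Theorem~\ref{main}.

\section{Preliminaries on normal families}

Throughout Sections 2--4, $Y$ is as in Theorem~\ref{action}, $G=\pi_1(Y)$, and $X=\mathbb H^3$ is the universal cover. The hypothesis implies that $G$ is left-orderable. Fix a simplicial triangulation $\T$ of $Y$ with $F$ faces, lift it to $X$, and fix a continuous equivariant map $h\colon X\to\R$.

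The {\em depth} of $x$ at level $t$ is $h(x)-t$. Comparisons of the depth with an integer are $G$--invariant. Hence the variation of $h$ on a set is bounded in terms of its diameter. Statements about the depth or diameter of a set will always refer to the union of the tetrahedra which it meets.

As $G$ has no global fixed point, some element moves all of $\R$ up by at least $1$. So there is a constant $D$ such that each vertex $v$ begins an edge path on which $h\ge h(v)-D$ and $h\to+\infty$. The analogous statement holds downwards.

\subsection{Cores}

Let $M\subset X$ be a codimension zero submanifold, closed as a subset, with boundary transverse to $\T$. A {\em piece} of $M$ is a component of its intersection with a closed simplex. Call $M$ {\em cellular} if its pieces are cells and no tetrahedron piece contains two pieces of the same edge. The pieces of dimension $3-i$ then give the $i$--handles of a handle decomposition.

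Call $M$ {\em normal} if $\partial M$ is a normal surface. Normal sets are cellular, and are determined up to normal isotopy by their edge pieces. Write $B'\le B$ if $B'$ is normally isotopic to a subset of $B$. A face has at most one {\em central} piece, meaning one which meets all three edges.

A collection $\I$ of edge pieces of a cellular set $M$ is {\em closed} if no face piece contains exactly one member, and if at each vertex either all or none of the edge pieces are members. Let $M(\I)$ be the union of the handles given by the members, the pieces containing them, and the vertices in them. This set is normal. Indeed, in a tetrahedron piece the members and their face pieces form a subgraph of $K_4$ without vertices of valence one, and such a graph is connected and has no separating edge.

Join two members containing no vertex if they are the only members in some face piece. The resulting equivalence classes are the {\em slabs} of $\I$, or of $M(\I)$.

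The {\em weight} $w(S)$ of a surface is its number of intersections with edges. For a compact connected polyhedron $C$, let $m(C)$ be the least weight of an embedded sphere in $X$ enclosing $C$. It is bounded in terms of the diameter of $C$. If $C\subset\Int M$, we say that $M$ is {\em convex at $C$} if it contains an enclosing sphere of weight $m(C)$. When an enclosing sphere is surgered along a disk which misses $C$, exactly one of the two new spheres encloses $C$.

\begin{lem}\label{local}
If a cellular set is convex at $C$, the sphere can be chosen within a distance of $C$ which is bounded in terms of the diameter of $C$.
\end{lem}
\begin{proof}
Surger along disks in face pieces until the sphere meets no face disjoint from $C$ in a closed curve. Every face which it meets now meets $C$ or contains one of its $m(C)$ points on edges. This bounds its diameter.
\end{proof}

We now fix some constants.
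\begin{itemize}
\item Let $r_0$ bound the diameter of a connected graph with at most $3F$ edges, each dual to a face. Let $R_0\ge1$ bound $m(C)$ for sets of diameter at most $r_0$, and put $\rho=3FR_0$.
\item A number $r\ge r_0$, depending only on $\T$ and $\rho$, will be specified in Subsection~\ref{count}. Let $R\ge\rho$ bound $m(C)$ for sets of diameter at most $r$.
\item Choose a positive integer $n_0$ so that, if $C$ has diameter at most $r$ and depth at least $n_0$, the sphere of Lemma~\ref{local} has depth at least $1$.
\end{itemize}
A {\em test set} at level $t$ is a compact connected polyhedron with diameter at most $r_0$ and depth at least $0$, or with diameter at most $r$ and depth at least $n_0$. A set is {\em $t$--convex} if it is convex at every test set in its interior. A closed collection $\I$, or the set $M(\I)$, is {\em $t$--good} if:
\begin{enumerate}
\item every slab has at most $R$ members, and at most $\rho$ members unless it has depth at least $1$;
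\item $h$ is unbounded above on every component of $M(\I)$.
\end{enumerate}

\begin{lem}\label{core}
A cellular set $M$ has a largest $t$--good collection $\I$. Write $\core_tM=M(\I)$.
\begin{enumerate}
\item[(a)] If $M\subset M'$ and $t\ge s$, then $\core_tM\le\core_sM'$.
\item[(b)] If $M$ is $t$--convex and $h$ is unbounded below on every component of $X\setminus M$, then $\core_tM$ has these two properties.
\end{enumerate}
\end{lem}
\begin{proof}
If $\I\subset\I'$ are closed, a slab of $\I'$ which meets $\I$ lies in a slab of $\I$. Thus a union of good collections is good. For (a), take the pieces of $M'$ containing members of $\I$, and close up at the vertices. Each slab of this collection is covered by part of a slab of $\I$, so the collection is $s$--good.

For (b), we may assume $M\ne X$. Every deleted edge piece is joined to $X\setminus M$ through deleted edge pieces, which proves the statement about the complement.

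Let $C$ be a test set in the core. Choose a least weight sphere $P\subset M$ as in Lemma~\ref{local}. The ball it bounds lies in $M$. Enlarge $\I$ to $\I'$ by adding all edge pieces which meet $P$ or contain a vertex. Then $\I'$ is closed: a face piece with just one member would miss $C$ and contain an arc of $P$ with both ends on that member, and we could reduce $w(P)$. Every slab of $\I'$ lies in a slab of $\I$ or consists of pieces meeting $P$. So $\I'$ satisfies condition 1, by the choice of constants.

Surger $P$ off the face pieces containing no member of $\I'$. Its ball then lies in the component of $M(\I')$ containing $C$. That component is good, so it belongs to the core.
\end{proof}

\subsection{A minimal family}

Let $L$ be a large integer. The {\em floor} at level $t$ is the union of those components of the full subcomplex on $\{h\ge t+L\}$ on which $h$ is unbounded above. A family of normal sets $B_t$, $t\in\R$, taken up to normal isotopy, is {\em admissible} if:
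\begin{enumerate}
\item $B_t\le B_s$ for $t\ge s$, and $gB_t=B_{gt}$;
\item $B_t$ is $t$--good and $t$--convex, and $h$ is unbounded below on every component of its complement;
\item $B_t$ contains the floor, and misses all edges of sufficiently negative depth, uniformly in $t$.
\end{enumerate}
Such families exist. For large $n$, take the components of the full subcomplex on $\{h<t-n\}$ on which $h$ is unbounded below. Remove their regular neighborhood from $X$, and apply $\core_t$. Passing to a core never disturbs the floor, since pieces containing vertices belong to no slab.

Every edge piece of a good set has an {\em address}: either a vertex which it contains, or a path of faces and edges leading to it from a central piece. The length of the path is bounded by the size of a slab. An address determines its piece, because a face piece contains at most one piece of each edge. If $B'\le B$, then an address in $B'$ is an address in $B$, and two addresses of the same piece of $B'$ give the same piece of $B$.

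It follows that the induced map on edge pieces is unique, and that $\le$ is a partial order on good sets. Moreover, along any chain of good sets, the pieces of a given edge change only finitely often. The number of changes is bounded in terms of the size of the slabs.

A descending chain of admissible families therefore stabilizes on compact sets at each level. The limit is $t$--convex by Lemma~\ref{local}, and its cores form an admissible lower bound. By Zorn's lemma there is a {\em minimal} admissible family, which we fix.

Choose representatives $B_t$ which are nested and equivariant, and which change in a tetrahedron only when the pieces of one of its edges change. This is done on edges first, then with straight arcs in faces, then in tetrahedra. All the $B_t$ are subcomplexes of one invariant subdivision. Put
$$B_{t-}=\bigcap_{s<t}B_s,\qquad B_{t+}=\bigcup_{s>t}B_s,$$
and let $A_t,A_{t\pm}$ be the closures of the complements. On a compact set, $B_{t\pm}$ agrees with $B_s$ for $s$ close to $t$ on the appropriate side. The function $h$ is unbounded above on each component of $B_{t+}$, and unbounded below on each component of $A_{t-}$. None of these sets has a compact component, so Alexander duality gives
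\begin{equation}\label{H2}
H_2(A_{t\pm})=H_2(B_{t\pm})=0.
\end{equation}
An edge {\em changes at $t$} if $B_{t-}$ and $B_{t+}$ differ on it.

\begin{lem}\label{uniform}
All slabs of $B_{t\pm}$ have at most $\rho$ members. Hence the number of pieces of an edge, and the number of levels at which it changes, are bounded in terms of $\T$ and $\rho$ alone.
\end{lem}
\begin{proof}
Follow an edge piece upwards in $t$ until it disappears. Its slab is covered by part of a slab at that level. So it suffices to treat a slab $J$ of $B_{t-}$ with a member disjoint from $B_{t+}$. All members of $J$ are then disjoint from $B_{t+}$.

A face whose central piece adjoins $J$ loses its central piece exactly at $t$. If two such incidences of a face and an edge differ by $g\in G$, then $gt=t$ and $gJ=J$. As $J$ is finite, $g=1$. So there are at most $3F$ incidences. The cores of the $2$--handles in $J$ thus form a mod $2$ chain whose boundary is a graph with at most $3F$ edges.

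Regard $J$ as a slab of $B_s$ for $s$ slightly below $t$. We may assume it has depth at least $1$. Each component of the graph is then a test set, and lies in a ball in $B_s$ whose boundary has weight at most $R_0$. Fill the graph in these balls to get a $2$--cycle in $B_s$. If $|J|>\rho$, some member of $J$ misses the balls, and so crosses the cycle once. Extend it by two proper rays in $A_s$. We obtain a proper line in $X$ crossing a compact cycle once, which is impossible.
\end{proof}

\section{Cutting along least weight surfaces}

Convexity controls loops in $B_t$ at large depth. Minimality will control loops in $A_t$ away from the floor.

\begin{prop}\label{cut}
For each $c$ there is a $c'$, independent of $L$, with the following property. Let $S_0\subset B_t$ be a compact, oriented, properly embedded surface. Suppose that $w(S_0)$, $|\chi(S_0)|$, the number of components of $\partial S_0$, and the number of its intersections with faces are at most $c$. If $\partial S_0$ has depth at most $L-c'$, then it is null-homologous in $A_t$.
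\end{prop}

\begin{proof}
We will cut the whole family along the translates of a well chosen surface, and show that the result is admissible.

Choose an invariant subdivision $\T'$ in which every $B_s$ is a subcomplex. After a small isotopy, we can arrange that $\partial S_0$ is normal and meets each edge of $\T'$ at most once.

Order the edges of $\T'$ invariantly as follows. Edges in the $2$--skeleton of $\T$ are heavier than all others. Subject to this, for every $s$, edges contained in $A_s$ are heavier than edges not contained in $A_s$. Break ties using a left order on $G$. For a compact surface $E$, let $\|E\|$ be the list consisting of $w(E)$ and then its intersection numbers with these edges. Compare lists lexicographically, heavier edges first.

Consider compact oriented surfaces in $B_t$ with boundary $\partial S_0$ and no closed components. Choose $S$ to minimize first $w-(R+1)\chi$, and then the list of intersection numbers.

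To see that this is possible, note that a minimizer of the first quantity has bounded weight and has no compressing disk of weight at most $R$. Its closed curves in faces of $\T$ can therefore be removed, after which it lies within a bounded distance of $\partial S_0$. If the surface was $\T'$--normal and had such curves, this lowers the list. So only finitely many edges matter, and the minimum exists. We take $S$ to be $\T'$--normal; it has no closed curves in faces of $\T$. Choose $c'$ so that $S$ stays away from the floor.

\medskip
\noindent{\bf Claim 1.} If $E\subset\Int B_t$ is an embedded disk with $\partial E\subset S$ and $w(E)\le R$, then $\partial E$ bounds a disk $\Delta\subset S$ with $\|\Delta\|\le\|E\|$.

When the interior of $E$ misses $S$, this follows from the choice of $S$. Otherwise induct on the number of circles of intersection. Let $E_0$ be an innermost subdisk of $E$ with $\|E_0\|$ least, and let $\Delta_0\subset S$ be the corresponding disk. If $\partial E\subset\Delta_0$, we are done. If not, take a disk $\Delta_1\subset\Delta_0$ which is innermost on $S$. Its boundary bounds $E_1\subset E$, and $\|E_1\|\ge\|E_0\|\ge\|\Delta_1\|$. Replace $E_1$ by a push-off of $\Delta_1$ and apply the inductive hypothesis.

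\medskip
We next position the translates of $S$. Begin with generic positions. A {\em route} is a sequence $e_0,f_1,e_1,\dots,e_{k-1},f_k$ of successively incident edges and faces of $\T'$, with $e_i\ne e_{i-1}$. Transport an orientation of $e_0$ along it by parallel normal arcs. Given a point $p$ of a translate on $e_0$, try to follow its arcs along the route, through interior points, to a point $p'\in e_{k-1}$. Record:
\begin{itemize}
\item $0$, if this is impossible;
\item the initial position of $p'$ in $e_{k-1}=[-1,1]$, if $p'$ is a boundary point;
\item otherwise $\pm1$, according to the end of $e_{k-1}$ cut off by the arc from $p'$ in $f_k$.
\end{itemize}
Order the routes invariantly, by length and then lexicographically. Order the points on $e_0$ by the first route at which their records differ. Such a route exists, since each point is joined by arcs to a boundary point.

On a single translate this is the existing order. We can therefore realize it by an equivariant normal isotopy. Use straight arcs, and normal disks which have no closed curves of intersection within a tetrahedron of $\T'$. The ordering of routes is compatible with deleting a first step, so we have:
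\begin{quote}
$(*)$ From any two interior points on an edge one can follow arcs which do not cross, until they end on different edges or one of them reaches a boundary point.
\end{quote}
The {\em level} of $gS$ is $gt$.

\medskip
\noindent{\bf Claim 2.} Let $S'\ne S$ be a translate of level at most $t$. Let $E\subset S'\cap\Int B_t$ be a disk of weight at most $R$ whose boundary misses $S$. Then $E$ misses $S$.

If not, take an innermost disk $E_0\subset E$, and the disk $\Delta\subset S$ with the same boundary. Claim 1, applied to both $S$ and $S'$, gives $\|\Delta\|=\|E_0\|$. Thus $S^*=(S\setminus\Delta)\cup E_0$ is also a minimizer, and its arcs are normal.

Push $S^*$ off $S$. The disjoint union has twice the edge weights of $S$, so its arcs form two parallel copies of those of $S$. Starting from the boundary, we see that one copy belongs to $S$ and the other to $S^*$. Each point of $\Delta$ on an edge therefore has an adjacent partner in $E_0$.

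Take two partners, and their arcs $\alpha\subset S$ and $\beta\subset S'$ in a face. If $\beta$ stays in $E_0$, the two arcs lead to another pair of partners. Otherwise $\beta$ crosses the arc of $S$ beside which $S^*$ continues, and that arc is $\alpha$. This contradicts $(*)$, unless $E_0$ meets no edge of $\T'$.

In the remaining case, an outermost arc of $E_0$ in a face has both ends on one normal disk of $S$, and hence on one normal arc. But two straight arcs cannot cross twice. This proves the claim.

\medskip
Fix $s$. List any finite set of translates of level at most $s$ as $S_1,S_2,\dots$, in order of nonincreasing level. Put $\Omega_j=\Int B_s\setminus(S_1\cup\dots\cup S_{j-1})$.

\medskip
\noindent{\bf Claim 3.} Let $E\subset\Omega_j$ be an embedded disk of weight at most $R$ with boundary on $S_j$, and let $\Delta\subset S_j$ be given by Claim 1. If $w(\Delta)=w(E)$, then $\Delta\subset\Omega_j$.

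Since $\|\Delta\|\le\|E\|$, the disk $\Delta$ meets no edge of $\T'$ lying in both $A_s$ and the $2$--skeleton of $\T$. So any circle of $\Delta\cap\partial B_s$ lies inside a tetrahedron of $\T$, and bounds a disk in $\partial B_s$ there. Take a circle outermost in $\Delta$, and push that disk into $\Int B_s$. The resulting disk meets only edges lighter than those crossed by the circle, contrary to Claim 1. Thus $\Delta\subset\Int B_s$. By Claim 2 it misses $S_1,\dots,S_{j-1}$.

\medskip
Let $M_s$ be $B_s$ cut along all translates of $S$ of level at most $s$. These sets are nested and equivariant, and contain the floors. The function $h$ is unbounded below on their complementary components.

They are also cellular. Inductively, a component of $S_j\cap\Omega_j$ in a tetrahedron lies in a ball piece. Were it not a disk, it would have a compressing disk there, and Claims 1 and 3 would give a contradiction. So tetrahedron pieces remain balls. Face pieces are cut only along arcs. No disk of $S$ in a tetrahedron meets an edge piece twice, since the usual edge compression would lower $w(S)$. Hence the condition on edge pieces holds for $B_t$ cut along $S$, and this condition passes to intersections.

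Finally, $M_s$ is $s$--convex. Let $C$ be a test set in $M_s$, and suppose that $P\subset\Omega_j$ is an enclosing sphere of weight $m(C)$. By Claim 1, each circle of $P\cap S_j$ bounds a disk in $S_j$. Surger $P$ along an innermost such disk $\Delta$, and keep the enclosing sphere. This replaces a disk $E\subset P$ by $\Delta$. Claim 1 and the definition of $m(C)$ give $w(\Delta)=w(E)$. By Claim 3 the new sphere lies in $\Omega_j$. Repeating, we move $P$ into $\Omega_{j+1}$. By Lemma~\ref{local}, only finitely many translates need be treated.

Lemma~\ref{core} now shows that $\core_sM_s$ is an admissible family. By minimality it equals $B_s$ up to normal isotopy. The inclusion $\core_tM_t\subset B_t$ is then bijective on edge pieces, so its complement is a collar of $\partial B_t$. This collar contains $S$, and the proposition follows.
\end{proof}

\section{An existence theorem for taut foliations}

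\subsection{An Euler characteristic count}\label{count}

A {\em cluster} at level $t$ is a component $V$ of the union of the tetrahedra containing an edge which changes at $t$. The stabilizer $H$ of $(V,t)$ is trivial or infinite cyclic. With rational coefficients, put
$$H^B_*(V)=H_*(B_{t-}\cap V,B_{t+}\cap V),\qquad H^A_*(V)=H_*(A_{t+}\cap V,A_{t-}\cap V).$$
These are finitely generated $\Q[H]$--modules. Their sums over the clusters at level $t$ are $H_*(B_{t-},B_{t+})$ and $H_*(A_{t+},A_{t-})$.

By Lemma~\ref{uniform}, $V/H$ has bounded size, and each edge has boundedly many pieces. Up to translation and normal isotopy, the cluster and the sets $B_{t\pm}$ near it thus belong to a finite list depending only on $\T$ and $\rho$.

Choose $r$ so that, for each member of this list with $H_2^B\ne0$, some nonzero class has support of diameter at most $r$. Choose $c$ so that, for each member with $H_2^A\ne0$, some nonzero class is represented near $V$ by a surface in $B_{t-}$ satisfying the bounds of Proposition~\ref{cut}.

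\begin{prop}\label{acyclic}
If $L$ is large enough, then $H_*^B(V)$ and $H_*^A(V)$ have rank zero for every cluster.
\end{prop}
\begin{proof}
The number of changes modulo $G$ is bounded independently of $L$. Given $k$, for large $L$ we can therefore find an integer $n$ with $n_0+k<n<L-k$ such that no cluster has a point of depth in $[n-k,n+k]$. Each cluster is {\em deep} or {\em shallow}, according to its side of this interval.

Take $k$ large. The set
$$B^\infty=\{x\mid x\in B_{h(x)-n}\}$$
is invariant, and agrees with some $B_s$ on any ball of a prescribed radius. It descends to a normal submanifold $Y_+\subset Y$, one of a finite list independent of $k$ and $L$. A sphere in $\partial Y_+$ would thus lift to a component of some $\partial B_s$, and give a compact component of $A_s$ or $B_s$. So there are no such spheres. With $Y_-$ the closure of $Y\setminus Y_+$, we obtain
\begin{equation}\label{chi}
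\chi(Y,Y_\pm)=-\tfrac12\chi(\partial Y_+)\ge0.
\end{equation}

For a deep cluster, $H_2^B=0$. Otherwise the chosen class would have nonzero boundary in $H_1(B_{t+})$, by \eqref{H2}. But this boundary is carried by test sets at levels slightly above $t$, which lie in balls. For a shallow cluster, $H_2^A=0$ in the same way, by Proposition~\ref{cut} at a level slightly below $t$.

The modules $H_0^A$ and $H_0^B$ have rank zero. Indeed, they are generated by noncompact components lying in $V$. There are none if $H$ is trivial, and finitely many if $H\cong\Z$. Hence the alternating sum of ranks of $H_*^B$ is nonpositive for a deep cluster, and that of $H_*^A$ is nonpositive for a shallow one.

Each open simplex of the subdivision leaves $B_t$ at a single level. Summing over orbits of deep clusters therefore gives $\chi(Y,Y_+)$, and summing over shallow ones gives $\chi(Y,Y_-)$. By \eqref{chi}, every term is zero. So all ranks of $H_*^B$ vanish in the deep case, and all ranks of $H_*^A$ vanish in the shallow case.

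Separate $\partial B_{t-}$ from $\partial B_{t+}$ by a small isotopy. Near $V$, the region between them is, modulo $H$, a compact cobordism with product sides. The two modules are its homology relative to its two ends. By Poincar\'e duality, one has rank zero exactly when the other does.
\end{proof}

\subsection{From the family to a foliation}

\noindent{\bf Proof of Theorem~\ref{action}.}
Blow up each level at which some edge changes to an interval $[t-,t+]$. Let $\mathcal C$ be the complement of the interiors of these intervals. For each edge, $\mathcal C$ is divided into finitely many closed segments on which the pieces of that edge are constant. Place one copy of the segment on the edge for each boundary point, equivariantly and in nested order. Join the points by straight arcs and normal disks.

This realizes the surfaces $\partial B_\tau$, $\tau\in\mathcal C$, as the leaves of an invariant co-oriented lamination. Let $\Lambda$ be its image in $Y$.

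A complementary region $W\subset X$ lies between some $\partial B_{t-}$ and $\partial B_{t+}$. Call its two boundary parts $R_-$ and $R_+$. Away from the clusters, $W$ is a product from $R_-$ to $R_+$. If both parts are nonempty, the cobordisms in Proposition~\ref{acyclic} need no $3$--handles. Their relative second homology is then torsion-free, so
\begin{equation}\label{W}
H_2(W,R_\pm;\Q)=0.
\end{equation}
If one part is empty, the image of $W$ is compact with Euler characteristic zero. There are no sphere leaves, so its boundary consists of tori.

\medskip
We first remove the torus leaves. A torus leaf has noncompact lifts, whose stabilizers fix a level $t$. Its fundamental group thus has infinite cyclic image, and it bounds a solid torus on whose lifts $h$ is bounded. Such a lift contains no component of $B_{t+}$ or $A_{t-}$. Consequently the leaf adjoins a complementary region on its inside, and is a limit of leaves on its outside.

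The longitudinal holonomy has no other nearby fixed point on the outside. Indeed, a fixed level $t'$ would give parallel torus leaves at both $t'-$ and $t'+$, and the inner one would violate the preceding conclusion. It also follows that there are finitely many torus leaves, since infinitely many would contain a parallel family accumulating on a torus.

The solid tori are nested or disjoint, because $G$ is not cyclic. The meridional holonomy is trivial. We may therefore enlarge each outermost solid torus slightly, so that its boundary meets $\Lambda$ transversely in meridians. Replace the lamination inside by meridian disks.

Every changed leaf meets the core of one of these solid tori, always with the same sign. Since $b_1(Y)=0$, such a leaf is not compact. The new lamination $\Lambda'$ thus has no sphere or torus leaves. Its lifted leaves are properly embedded and noncompact. The surviving complementary regions have changed only in their product parts, and all satisfy \eqref{W}.

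\medskip
The lamination $\Lambda'$ is essential. Its complementary regions are irreducible, since no leaf lies in a ball. Their ends are products between $R_-$ and $R_+$, so there are no end-compressions.

Suppose that $R_\pm$ has a compressing disk in $W$. By \eqref{W}, this disk cuts off a compact submanifold whose remaining boundary lies in $R_\pm$. That submanifold has a boundary component of positive genus. It therefore contains a nonseparating oriented surface with boundary in $R_\pm$, contrary to \eqref{W}.

By Gabai and Oertel \cite{GO}, the complementary regions are $\pi_1$--injective. Their groups fix points of $\R$, and so are cyclic. Each region is therefore a product, or a solid torus with essential nonmeridional sutures and with product ends attached. Fill the former by products and the latter by stacks of saddles, extending over the ends by suspension \cite[Chapter 4]{CalBook}. The result is a co-oriented foliation without torus leaves, and such a foliation is taut. \qed

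\section{Flows on branched double covers}

Let $K$ be a hyperbolic L-space knot, and put $Y=\Sigma(K)$ and $G=\pi_1(Y)$. Up to mirroring, $K$ is fibered and strongly quasipositive \cite{Ni,Hed}. So its fractional Dehn twist coefficient is nonzero \cite{HKM}. The degeneracy locus meets the meridian exactly once, since $S^3$ has no essential lamination \cite{GO}. The suspension flow thus lifts to a pseudo-Anosov flow on $Y$, in which the lift of $K$ is a regular orbit \cite[Section 3]{BGH}.

If the flow has no singular orbit, its weak stable foliation proves Theorem~\ref{cover}: it has no compact leaves, and it is co-orientable because $H^1(Y;\F)=0$.

We assume from now on that there is a singular orbit. Then $Y$ is hyperbolic. Indeed, $K$ has no essential Conway sphere \cite{LMZ}, so $Y$ is geometric by the orbifold theorem. Seifert and Sol manifolds carry no singular pseudo-Anosov flows \cite{BF}.

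\subsection{Perfect fits}

We use the standard theory of the orbit plane $\OO$ and its ideal circle $\partial\OO$; see \cite{Fen,BM}. The orbifold group $\Gamma=\pi_1(S^3\setminus K)/\langle\!\langle\mu^2\rangle\!\rangle$, which contains $G$ with index two, acts on both preserving orientation. Call the lifts of $K$ in $\OO$ {\em marked points}. Each marked point $k$ is fixed by a half-turn $\sigma_k\in\Gamma$, which exchanges the ends of each leaf through $k$.

In this section a {\em face} is a regular leaf, or the union of two adjacent prongs of a singular leaf. We denote it by its pair of endpoints. We recall the following facts.
\begin{itemize}
\item Singular leaves are dense.
\item A stable and an unstable leaf which intersect have no common endpoint. Rays with a common endpoint are joined by a chain of perfect fits.
\item The fixed points of a nontrivial element of $G$ are joined by chains of lozenges.
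\item Nonseparated leaves produce two lozenges sharing a side. If there are no nonseparated leaves, the faces form a closed set of pairs of distinct points of $\partial\OO$.
\end{itemize}
The next proof uses the holonomy calculation familiar from surgeries on suspension flows; compare \cite{BI}.

\begin{lem}\label{fit}
Every perfect fit rectangle contains infinitely many marked points. All perfect fits have the same handedness.
\end{lem}
\begin{proof}
A perfect fit rectangle without marked points would lift to the universal cover of the fiber, whose singular flat structure has no perfect fits. Shrinking towards the ideal corner proves the first statement.

Off the marked points, unstable length is defined locally up to scale. The scale has the same monodromy $\kappa\ne1$ counterclockwise around every marked point. Draw a perfect fit rectangle with horizontal unstable leaves, with its ideal corner at the top, and with no marked points on its sides. Fix the scale along the compact vertical side and transport it horizontally.

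As a horizontal segment moves up past a marked point, the length of the part beyond that point is multiplied by $\kappa^{\pm1}$. The sign depends only on the handedness. At all other times the length is constant. The top side is a complete ray of infinite length, so the factor must exceed $1$. This determines the handedness.
\end{proof}

It follows that lozenges never share a side, and that the leaf spaces are Hausdorff. Distinct leaves of the same foliation have no common endpoint. We will repeatedly use this consequence:
\begin{quote}
$(**)$ If two faces of one foliation share an endpoint, no face of the other foliation is linked with one of them and shares an endpoint with the other.
\end{quote}

\subsection{Stabilizers}

\begin{lem}\label{finite}
A nontrivial element of $G$ fixes only finitely many points of $\OO$.
\end{lem}
\begin{proof}
A {\em ladder} consists of distinct points of $\partial\OO$ in the cyclic order
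$$\dots,u_{-1},u_0,u_1,\dots,v_1,v_0,v_{-1},\dots,$$
such that $a_i=(u_i,v_{i-1})$ is a stable face and $c_i=(u_{i-1},v_i)$ is an unstable face. Its {\em corner} $x_i$ is the intersection of the leaves of $a_i$ and $c_i$. The corners are distinct, since $c_{i+1}$ misses the leaf of $a_i$. Let $Q_i$ be the region bounded by $a_i,c_i,a_{i+1},c_{i+1}$. By Lemma~\ref{fit} it contains infinitely many marked points. On either side of the ladder, we write $<$ for the direction of increasing index.

Suppose that $g$ has infinitely many fixed points. Only finitely many corners of the chains joining them are singular. Indeed, two such corners in the same $G$--orbit differ by an element of the maximal cyclic subgroup containing $g$. Since lozenges do not share sides, we obtain arbitrarily long ladders.

\medskip
\noindent{\bf Claim 1.} There is a bi-infinite ladder.

Translate so that the middle corners converge, and pass to a subsequence in which every $u_i$ and $v_i$ converges. The limits $u_{-1},u_0,v_0,v_{-1}$ are distinct. Suppose that $u_{i-1},u_i,v_i,v_{i-1}$ are distinct. If $u_{i+1}=u_i$, then $a_i,a_{i+1},c_i$ contradict $(**)$. Similarly $v_{i+1}\ne v_i$. If $u_{i+1}=v_{i+1}$, then $a_{i+1}$ and $c_{i+1}$ make a perfect fit of the wrong handedness. Induction in both directions proves the claim.

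\medskip
A {\em zigzag} is a bi-infinite sequence whose consecutive pairs are alternately stable and unstable faces. A ladder is the union of two zigzags. Let $I_j$ be the arc $[u_j,u_{j+1}]$ for even $j$, and $[v_j,v_{j+1}]$ for odd $j$. Let $\mathcal Z$ be the compact set of zigzags with $z_j\in I_j$ for all $j$ and with $(z_{-1},z_0)$ stable.

\medskip
\noindent{\bf Claim 2.} The ladder can be chosen so that $\mathcal Z$ consists only of its own two zigzags.

Two members of $\mathcal Z$ with a common term coincide. Indeed, if $z_j=z'_j$ and $z_{j+1}<z'_{j+1}$, then the face $(z_{j+1},z_{j+2})$ contradicts $(**)$; the backward direction is the same. So any two distinct members form a ladder.

A singular stable leaf through $Q_0$ has two endpoints in $I_0$ or two in $I_{-1}$. They cannot both be terms of members of $\mathcal Z$, since consecutive stable faces of a ladder lie in different leaves. Hence the projection of $\mathcal Z$ to this arc has a gap. The two zigzags at the ends of the gap form the required ladder.

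\medskip
Fix such a ladder, and a marked point $k\in Q_i$. The points $u'_j=\sigma_kv_{2i-j}$ and $v'_j=\sigma_ku_{2i-j}$ form a second ladder, whose $i$-th region also contains $k$.

Suppose that $u'_i\ne u_i$. Exchange the roles of the ladders if necessary so that $u_i<u'_i$. The half-turn and the two leaves through $k$ then give
$$u_i<u'_i<u_{i+1},\qquad v_i<v'_i<v_{i+1}.$$
The face $a'_{i+1}$ starts ahead of $a_{i+1}$, so it ends ahead of it. It does so strictly, by $(**)$ applied with $c'_i$. Thus $u_{i+1}<u'_{i+1}$, and likewise $v_{i+1}<v'_{i+1}$. Repeating with the two ladders in alternation, and then backwards, we find that they interleave strictly at every index. This gives a third member of $\mathcal Z$, a contradiction.

So every marked point $k\in Q_i$ has $\sigma_ku_i=v_i$, and $\sigma_k$ exchanges $x_i$ and $x_{i+1}$. The product of two such half-turns is a nontrivial element of $G$ fixing both corners. Since corner stabilizers are cyclic, these products all have the same axis in $\mathbb H^3$, for all $i$. The half-turns preserve this axis, and so generate a virtually cyclic group. In that group $x_0$ has an infinite stabilizer and an infinite orbit, which is impossible.
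\end{proof}

\begin{lem}\label{stab}
The stabilizer $H\subset G$ of any $\xi\in\partial\OO$ is trivial or infinite cyclic.
\end{lem}
\begin{proof}
If $\xi$ is an endpoint of a leaf, $H$ preserves that leaf and is cyclic. Otherwise $\xi$ determines an end of the stable leaf space, which is a tree, and $H$ fixes this end.

Suppose that $1\ne g\in H$ fixes a leaf. Each fixed leaf contains a fixed point, so by Lemma~\ref{finite} there is a last fixed leaf $\ell$ on the ray towards $\xi$. Consider the unstable ray which leaves the fixed point of $\ell$ on the side of $\xi$. The stable leaves crossing it share a $g$--invariant initial segment with the ray to $\xi$. A second endpoint of this segment would be fixed, so there is none. The unstable ray therefore ends at $\xi$, a contradiction.

Thus $H$ acts freely on the tree, and H\"older's argument applies. Call an element positive if it moves leaves near $\xi$ towards $\xi$. This defines a bi-invariant order, which is Archimedean because there are no fixed points. So $H$ is abelian, and hence cyclic.
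\end{proof}

\noindent{\bf Proof of Theorem~\ref{cover}.}
We lift the action as in \cite{BGH}. Since $H^2(S^3\setminus K;\Z)=0$, the action of the knot group on $\partial\OO$ lifts to $\R$. The element $\mu^2$ acts as translation by an integer $j$. Restrict to the subgroup of elements $\gamma$ whose linking number with $K$ is even, and compose the action of $\gamma$ with translation by $-j\operatorname{lk}(\gamma,K)/2$. The new action descends to $G$. Its point stabilizers are cyclic by Lemma~\ref{stab}, so Theorem~\ref{action} applies. \qed

\section{Knots with the Khovanov homology of $T(3,4)$}

We begin with the constraint from $\mathrm{Pin}(2)$ symmetry. The first half of the proof adapts the geography restriction of Hanselman, Kutluhan and Lidman \cite{HKL} to a spin rational homology sphere.

\medskip
\noindent{\bf Proof of Proposition~\ref{pin}.}
Put $Y=\Sigma(K)$ and $\sigma=\sigma(K)$. The knot bounds a complex curve of genus $g$ in $B^4$. The double cover $Z$ branched along it is a spin Stein filling of $Y$ \cite{LP}. It has $c_1=0$, $b_1=0$, $b_2=2g$ and signature $\sigma$.

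Suppose that $\HFr(Y)\cong\F$. By conjugation symmetry it lies in the unique spin structure $\mathfrak s$. Let $d=d(Y,\mathfrak s)$. Consider Manolescu's $\mathrm{Pin}(2)$--equivariant Floer spectrum \cite{Man}. Its $S^1$--Borel cohomology is the graded dual of $HF^+(Y,\mathfrak s)$ \cite{LM,KLT}. So it equals
$$\F[U]\,b\oplus\F\,x,\qquad \deg b=d,\quad \deg U=2.$$

Take the spectral sequence of the extension $S^1\to\mathrm{Pin}(2)\to\Z/2$, and invert the generator $Q$ of $H^1(\Z/2;\F)$. Suppressing powers of $Q$, its first page is the module above, and $d_i$ lowers degree by $i-1$. It is a module over the spectral sequence of a point, in which $d_1=d_2=0$ and $d_3U=1$. Thus $d_1$ and $d_2$ are $U$--linear, while
$$d_3U+Ud_3=1.$$
In particular, every element of $E_3$ killed by $U$ is divisible by $U$. The class $x$ is a cycle for $d_1$ and $d_2$, so it must be hit by one of them, necessarily from $b$. Hence $\deg x\in\{d,d-1\}$, and $E_3$ is freely generated by $Ub$.

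The $d_3$--cycles therefore lie in degrees congruent to $d+2$ modulo $4$. In high degrees, localization identifies the spectral sequence with that of the $S^1$--fixed sphere. There the cycles lie in degrees congruent to $2\beta(Y,\mathfrak s)$, and Manolescu's invariant satisfies $\beta\equiv-\sigma/8\pmod2$ \cite{Man}. We conclude that
\begin{equation}\label{d}
d\equiv-\sigma/4+2\pmod4.
\end{equation}

By Plamenevskaya's theorem \cite{Pla}, the relative invariant of $Z$ in $\widehat{HF}(Y,\mathfrak s)$ is nonzero, since it pairs nontrivially with the contact class. It lies in the image of $HF^-(Y,\mathfrak s)$. That image is supported in degrees $d$ and $\deg x+1$, and so in $\{d,d+1\}$. But the relative invariant has degree
$$\frac{-4g-3\sigma}{4}=-\frac{\sigma}{4}-\frac{2g+\sigma}{2}\equiv-\frac{\sigma}{4}\pmod4.$$
This contradicts \eqref{d}. \qed

\medskip
Now suppose that $Kh(K;\F)\cong Kh(T(3,4);\F)$. Over $\F$, the unreduced groups determine the reduced ones \cite{Shu}. The latter have Poincar\'e polynomial
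$$q^6+t^2q^{10}+t^3q^{12}+t^4q^{12}+t^5q^{16}.$$
The Jones polynomial is $V_K(t)=t^3+t^5-t^8$. It follows that $K$ is a knot of determinant $3$, and that
$$\tfrac12\Delta_K''(1)=-\tfrac16V_K''(1)=5.$$

\begin{lem}\label{HFK}
$K$ is a strongly quasipositive L-space knot of genus three. It has the Alexander polynomial of $T(3,4)$, and $\sigma(K)\equiv-6\pmod8$.
\end{lem}
\begin{proof}
Over $\F$, there is a spectral sequence from the reduced Khovanov homology of the mirror of $K$ to $\widehat{HFK}(K)$, which respects relative $\delta$--gradings \cite[Theorems 1.1 and 1.2]{Nahm}. If $\widehat{HFK}(K)$ had dimension less than five, $K$ would be the unknot or a trefoil \cite{HW}. So the spectral sequence collapses. Four generators share a $\delta$--grading, and the fifth lies in an adjacent one.

By symmetry, the fifth has Alexander grading $0$, and the others have gradings $\pm a,\pm b$ with $a\ge b\ge0$. Since $\Delta_K(1)=1$, these two pairs contribute opposite signs. Thus $a^2-b^2=5$, which gives
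$$\Delta_K=t^3-t^2+1-t^{-2}+t^{-3}.$$

List the generators as $x_3,x_2,x_0,x_{-2},x_{-3}$. A horizontal or vertical arrow of length $k$ in the knot Floer complex changes $\delta$ by $k-1$. Such arrows can therefore join only neighbors in this list. The vertical arrows match four of the five generators.

Suppose that $x_0$ is unmatched. Then there is a vertical arrow $x_3\to x_2$ and, by symmetry, a horizontal arrow $x_2\to x_3$. Both have length one, and nothing can cancel their composite in $\partial^2$. So $x_3$ or $x_{-3}$ is unmatched, and the arrows form a staircase or its dual. By the surgery formula, $K$ or its mirror has a positive L-space surgery. That knot is strongly quasipositive of genus three, and has Rasmussen invariant $6$. The Khovanov homology gives $s(K)=6$, so it is $K$ itself.

For a knot of determinant $3$, the value $V_K(e^{\pi i/3})=\pm i\sqrt3$ determines the linking form of the branched double cover \cite{Lip}. By Milgram's formula, this form determines the signature modulo $8$. Hence $\sigma(K)\equiv\sigma(T(3,4))=-6$.
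\end{proof}

\noindent{\bf Proof of Theorem~\ref{main}.}
Suppose that $K$ is hyperbolic. By \cite{OS}, $\dim\widehat{HF}(\Sigma(K))\le5$. This dimension equals $3$ plus twice the number of cyclic summands of $\HFr(\Sigma(K))$, so there is at most one summand. By Theorem~\ref{cover} and \cite{Lin}, there is a summand $\F$. Thus $\HFr(\Sigma(K))\cong\F$, contrary to Lemma~\ref{HFK} and Proposition~\ref{pin}.

Suppose that $K$ is a satellite with companion $C$. The pattern of a satellite L-space knot is a closed braid \cite{BMo}, of some index $w\ge2$. The companion is fibered, so $\Delta_C(t^w)$ is a nonconstant factor of
$$\Delta_K\doteq(t^2-t+1)(t^4-t^2+1).$$
This forces $w=2$ and $g(C)=1$. As $K$ is a positive L-space knot of genus three, it is the $(2,3)$--cable of the right-handed trefoil. That cable has signature $-2$, again contrary to Lemma~\ref{HFK}.

So $K$ is a positive torus knot. Its Alexander polynomial shows that it is $T(3,4)$. \qed

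\end{document}
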